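# Chaos in the Mackey–Glass equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mackey–Glass equation $x'=-\gamma x+\beta x(t-\tau)/(1+x(t-\tau)^n)$ has a horseshoe for every exponent $n>3$, on an unbounded open set of parameters $(\beta,\gamma,\tau)$. It therefore has positive topological entropy, infinitely many hyperbolic periodic orbits, and transverse homoclinic orbits. The proof is analytic. When the delay is proportional to the logarithm of the gain, a logarithmic blow-up leads to a max-plus equation with explicit chaotic relaxation oscillations, and we show that these persist.

## 1. Introduction

In 1977 Mackey and Glass [15] observed irregular numerical solutions of

$$x'(t)=-\gamma x(t)+\beta f(x(t-\tau)),\qquad f(x)=\frac{x}{1+x^n}.\tag{1}$$

Proving that (1) is chaotic has been an open problem since then. Walther's survey [21] calls it "a challenge which calls for new ideas". Hénot, Lessard and Mireles James [11] computed transverse homoclinic orbits numerically, and state that a rigorous proof of chaos "remains an important conjecture in the field".

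**Previous results.** Chaos has been proved for delay equations with specially constructed nonlinearities. An der Heiden and Walther [1] treated smoothed step functions. Lani-Wayda [13] treated a one-humped nonlinearity without the decay term, which [21] describes as the result closest to (1). For (1) itself, the strongest results I know concern individual periodic orbits:

- Bartha, Krisztin and Vígh [2] obtained stable periodic orbits for large $n$. See [3, 4] for extensions and for connecting orbits in related equations.
- Computer-assisted proofs give finitely many periodic orbits at given parameters [14, 18, 19, 20], including three at $\beta=2$, $\gamma=1$, $\tau=2$, $n=9.65$ [19].

To my knowledge, chaos has not been proved for (1) at any parameter value.

**The result.** We use only the following properties of $f$. They also hold, for example, for $x/(1+x)^n$.

**(F)** $f\in C^1[0,\infty)$ is positive and real analytic on $(0,\infty)$, $f(0)=0$, $f'(0)=1$, and $xf'(x)/f(x)\to-(n-1)$ as $x\to\infty$.

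Let $n>3$ be real and put $m=n-1$. Define

$$K=(m-1)^2-\frac1{m^2-1},\quad c_-=\frac{K(m-1)}{Km-m+2},\quad c_+=\frac{(m-1)^2}{m},\quad \theta(c)=1+\frac{m-1+nc}{m^2}.$$

Then $(m-1)/m<c_-<c_+$. The second inequality is equivalent to $K>(m-1)/m$, which holds because $(m-1)^2-(m-1)/m>1/2>1/(m^2-1)$.

**Theorem.** *Let $n>3$, assume (F), and let $\Theta$ be a compact subset of $(\theta(c_-),\theta(c_+))$. There is $g_0$ such that the following holds whenever*

$$\beta/\gamma>g_0,\qquad \frac{\gamma\tau}{\log(\beta/\gamma)}\in\Theta .$$

*Equation (1) has a $C^1$ Poincaré map $P$, defined on an open set of positive histories in the section $\{x(0)=1\}$, with return times between $8\tau$ and $12\tau$. There is a compact set $\Lambda=P(\Lambda)$ such that:*

1. *$P|_\Lambda$ is topologically conjugate to the full shift on $\{0,1\}^{\mathbb Z}$.*
2. *Along every orbit $(\phi_k)_{k\in\mathbb Z}$ in $\Lambda$, the only bounded solution of $\xi_{k+1}=DP(\phi_k)\xi_k$ is zero.*
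3. *Equation (1) has infinitely many hyperbolic periodic orbits with transverse homoclinic orbits. It has a compact invariant set of topological entropy at least $(\log2)/(12\tau)$.*

For both classical exponents, $n=9.65$ and $n=10$, one can take $\Theta=[1.22,1.97]$. The threshold $g_0$ is not computed, so the theorem makes no assertion at the traditional gain $\beta/\gamma=2$. Nor does it assert that $\Lambda$ attracts.

**Method.** We seek a horseshoe near a singular limit, as in Chiba's work on fast–slow systems [6]. He blows up the degenerate part of a relaxation oscillation to obtain an explicit transition map. He then ties a second parameter logarithmically to the singular one, so that the slow phase fails to erase one expanding direction, and this produces a horseshoe.

Here we tie the decay $e^{-\gamma\tau}$ over one delay to a power of the gain, and we blow up $x=0$ and $x=\infty$ logarithmically. A max-plus equation takes the place of Chiba's Painlevé equation. The direction that survives is the size of a secondary spike.

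Exponential substitutions and large-parameter reductions for delay equations appear in [9, 12], and max-plus limits in [16]. The fixed point argument in Section 5 is a form of the method of covering relations [8, 22].

## 2. The logarithmic blow-up

Fix $c\in(c_-,c_+)$ and set

$$\ell=\frac{m-1}{m},\qquad \lambda=\frac mn,\qquad d=\ell+\frac cm,\qquad D=d+\frac1n,\qquad \Pi=2d+1 .$$

Then $D/\lambda=\theta(c)$, and

$$\ell<c<(m-1)\ell,\qquad -\lambda<\ell-D<0,\qquad 2D<\Pi<3D.\tag{2}$$

The inequality $-\lambda<\ell-D$ follows from $c/m<\ell^2<(m-1)/n$.

Put $\varepsilon=D/(\gamma\tau)$, $\lambda'=\varepsilon\log(\beta/\gamma)$ and $y(t)=\varepsilon\log x(t/(\varepsilon\gamma))$. Equation (1) becomes

$$y'(t)=-1+\exp\frac{G_\varepsilon(y(t-D))-y(t)}{\varepsilon},\qquad G_\varepsilon(y)=\lambda'+\varepsilon\log f(e^{y/\varepsilon}).\tag{3}$$

**Convention.** "$\varepsilon\to0$" means $(\varepsilon,\lambda')\to(0,\lambda)$, and "small $\varepsilon$" has the corresponding meaning. By compactness of $\Theta$, it suffices to prove the conclusions of the theorem for each fixed $c$ and all small $\varepsilon$. Constants $C$ do not depend on $\varepsilon$.

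By (F), the functions $G_\varepsilon$ are uniformly Lipschitz, and they converge locally uniformly to

$$G(y)=\lambda+\min(y,-my).$$

Their derivatives converge to $G'$ locally uniformly away from $0$. Moreover,

$$G_\varepsilon(y)\le\lambda'+y+C\varepsilon\quad(y\in\mathbb R),\qquad G_\varepsilon(y)\ge\lambda'+y-C\varepsilon\quad(y\le0).\tag{4}$$

Write $y_t\in C[-D,0]$ for the history at time $t$, with the supremum norm. A *solution on $[t_0,\infty)$* has an arbitrary continuous history at $t_0$. It is given by

$$e^{(t+y(t))/\varepsilon}=e^{(t_0+y(t_0))/\varepsilon}+\frac1\varepsilon\int_{t_0}^te^{(s+G_\varepsilon(y(s-D)))/\varepsilon}\,ds.\tag{5}$$

We use Laplace's principle in the following form. Suppose $r_j\to r$, that $H_j\to H$ in $C[t_0,t_1]$, that $H(t_0)\le r$, and that $\varepsilon_j\to0$. Then

$$\varepsilon_j\log\Big(e^{r_j/\varepsilon_j}+\frac1{\varepsilon_j}\int_{t_0}^te^{H_j/\varepsilon_j}\Big)\longrightarrow\max\Big(r,\max_{[t_0,t]}H\Big).\tag{6}$$

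The convergence is uniform in $t$, since the functions are monotone and the limit is continuous. This leads to the *limit equation*

$$R(t)=\sup_{s\le t}H(s),\qquad\text{where } R(t)=t+Y(t),\quad H(t)=t+G(Y(t-D)).\tag{7}$$

Differences of solutions satisfy an averaging formula. Let $y,\tilde y$ solve (3). For $\nu\in[0,1]$ put

$$r_\nu=t_0+(1-\nu)y(t_0)+\nu\tilde y(t_0),\qquad H_\nu(s)=s+(1-\nu)G_\varepsilon(y(s-D))+\nu G_\varepsilon(\tilde y(s-D)),$$

and let $Z_\nu=e^{r_\nu/\varepsilon}+\varepsilon^{-1}\int_{t_0}^te^{H_\nu/\varepsilon}$. Integrating $\partial_\nu(\varepsilon\log Z_\nu)$ over $[0,1]$ gives

$$(\tilde y-y)(t)=\mu_0\,(\tilde y-y)(t_0)+\int_{t_0}^t\big[G_\varepsilon(\tilde y(s-D))-G_\varepsilon(y(s-D))\big]\mu(s)\,ds,\tag{8}$$

where

$$\mu_0=\int_0^1\frac{e^{r_\nu/\varepsilon}}{Z_\nu}\,d\nu,\qquad \mu(s)=\int_0^1\frac{e^{H_\nu(s)/\varepsilon}}{\varepsilon Z_\nu}\,d\nu,\qquad \mu_0+\int_{t_0}^t\mu=1 .$$

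**Lemma 1.** *(i) For each $T$ there is $C_T$, independent of $\varepsilon$, such that $|\tilde y-y|\le C_T\|\tilde y_{t_0}-y_{t_0}\|$ on $[t_0,t_0+T]$.*

*(ii) Let $Y$ be a continuous solution of (7) on $(-\infty,t_1]$. If $\varepsilon\to0$ and $y_{t_0}\to Y_{t_0}$, then $y\to Y$ uniformly on $[t_0,t_1]$.*

*Proof.* Proceed by steps of length $D$. Use (8) for (i), and (5)–(6) for (ii). ∎

## 3. Chaotic solutions of the limit equation

### Polygons

Define

$$A(z)=c-(m-1)z,\qquad B(z)=m(c-\ell)-(m^2-1)z.$$

A *tooth* is a pair $(u,z)$ with

$$0<u<\ell,\qquad \max(0,d-1)<z<\min(d,u+1),\qquad z\ne\ell .$$

It is *small* if $z<\ell$ and *large* if $z>\ell$. Its *successor* is

$$(u',z')=\begin{cases}(z,\;A(z))&\text{if it is small},\\ (u,\;m(z-\ell)-(m-1)u)&\text{if it is large}.\end{cases}\tag{9}$$

A sequence of teeth $(u_k,z_k)_{k\le N}$, with $N\le\infty$, is *admissible* if each tooth is the successor of the preceding one.

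To such a sequence we associate a continuous piecewise linear function $Y$, its *polygon*. Write $\searrow\!\rho$ for an edge $Y=\rho-t$, and $\nearrow\!\kappa$ for an edge $Y=m(t-\kappa)$. With time measured from $k\Pi$ and $(u,z)=(u_k,z_k)$, *cycle $k$* consists of the edges

$$\searrow0,\ \nearrow u,\ \searrow z,\ \nearrow d,\ \searrow(d+1),\ \nearrow(d+u),\ \big[\searrow(d+1+u),\ \nearrow(d+z)\big],\ \searrow(d+1+z),\ \nearrow2d .$$

The bracketed pair is present only if $z>u$. The next edge is $\searrow\Pi$, the first edge of cycle $k+1$. If $N<\infty$, we stop at time $(N+1)\Pi$.

Edges $\searrow\!\rho$ and $\nearrow\!\kappa$ meet at time $(\rho+m\kappa)/n$ and height $\lambda(\rho-\kappa)$. The labels of each kind increase, so $Y$ is well defined. The two valleys adjacent to the pair $\nearrow u,\searrow z$ are negative. The tooth inequalities give $Y>0$ on $(d,\Pi)$.

In each cycle put

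$$p=\frac{z+mu}n,\qquad q=\frac{z+md}n,\qquad \sigma=\max(z,p).$$

Then $Y<0$ on $(\sigma,d)$. The open time intervals of the edges $\searrow0$, $\searrow z$ and $\searrow(d+1+u)$ are

$$E_1=\Big(-\lambda,\frac{mu}n\Big),\qquad E_2=(p,q),\qquad E_3=\Big(D+u,\ D+\frac{u+mz}n\Big).$$

The last exists only if $z>u$. For a small tooth, $\sigma<\ell<q$, so

$$0\in E_1,\qquad \ell\in E_2,\qquad Y(0)=0,\qquad Y(\ell)=z-\ell<0.\tag{10}$$

For a large tooth, $u<\ell<z$ gives $Y(\ell)>0$.

Call $t$ a *contact time* if $H(t)=R(t)$.

**Lemma 2.** *Every polygon solves (7). The intervals $E_1,E_2,E_3$ contain no contact times.*

*Proof.* As $s$ traverses $Y$, the function $H(s+D)$ behaves as follows. It increases on negative rising pieces and on positive falling pieces. It is constant on negative falling pieces. It strictly decreases on positive rising pieces.

The table lists, in order, all pieces in one cycle on which it increases. On the translate of each piece by $D$, we have $G(Y(t-D))=m(t-\kappa)$. The entries follow by substitution, using $D+\lambda=d+1$ and $D-\lambda/m=d$.

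| Row | Piece of $Y$ | $\kappa$ | Final value of $H$ |
|---|---|---|---|
| 1 | positive part of $\searrow0$ | $d$ | $d+1$ |
| 2 | negative part of $\nearrow u$ | $d+u$ | $d+1+\min(u,z)$ |
| 3 | positive part of $\searrow z$, if $z>u$ | $d+z$ | $d+1+z$ |
| 4 | negative part of $\nearrow d$ | $2d$ | $\Pi$ |
| 5 | $\searrow(d+1)$ | $\Pi$ | $\Pi+m(u-\ell)$ |
| 6 | $\searrow(d+1+u)$, if $z>u$ | $\Pi+u$ | $\Pi+m(z-\ell)-(m-1)u$ |
| 7 | $\searrow(d+1+z)$ | $\Pi+z$ | $\Pi+A(z)$ |

Rows 1–4 set successive records for $H$. Row 5 ends strictly below $\Pi$. For a small tooth, so does row 6. For a large tooth, so does row 7, because $c<(m-1)\ell$. By (9), the remaining one of rows 6 and 7 has $\kappa=\Pi+u'$ and sets the record $\Pi+z'$. Row 1 of the next cycle exceeds this record.

The function $\sup_{s\le t}H(s)-t$ follows the line $m(t-\kappa)$ while a record is being set, and otherwise has slope $-1$. It is continuous and runs through the same lines as $Y$ in the same order, so it equals $Y$. In a last cycle, the pieces after row 4 have $\kappa\ge\Pi$ and set no record before time $\Pi$.

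The intervals $E_1$, $E_2$, $E_3$ begin at the end of a record from row 4, from row 6 or 7, and from row 2, respectively. In each case the next piece of $Y$ is positive and rising, so $H$ drops strictly below the record. By the strict inequalities above, it stays below until the next rising edge begins. ∎

### Symbolic coding

Put $e=m(c-\ell)$, $z^*=e/(m^2-1)$ and $W=(0,\min(\ell,e))$. By (2), $A^{-1}$ maps $[0,\ell]$ into $(z^*,\ell)$. The condition $c>c_-$ says exactly that

$$A^{-2}(z^*)=\frac{(m-2)c+z^*}{(m-1)^2}<e .$$

Hence $A^{-2}$ and $B^{-1}$ both map $[0,z^*]$ into $W$, and $B^{-1}(W)\subset(0,z^*)$. Also,

$$A(z)<d\iff z>d-1.\tag{11}$$

Let $z''\in W$, $z=B^{-1}(z'')$ and $z'=A(z)$. Then

$$m(z'-\ell)=z''+(m-1)z=z''+c-z',\qquad z'-z=\ell+\frac{z''-z}{m}<1 .$$

The first identity gives $z'>\ell>d-1$, and then $m(z'-\ell)<c$, that is, $z'<d$. Thus $(z,z')$ is a large tooth with successor $(z,z'')$. By (11), $z>d-1$.

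It follows that the affine contractions

$$h_0=B^{-1}\circ B^{-1},\qquad h_1=B^{-1}\circ A^{-2}$$

map $[0,z^*]$ into $(\max(0,d-1),z^*)$. Choose compact intervals $J',J$ in the latter interval with $h_i([0,z^*])\subset\operatorname{int}J'$ and $J'\subset\operatorname{int}J$. The inverses $T_i=h_i^{-1}$ have slopes

$$T_0'=(m^2-1)^2,\qquad T_1'=-(m^2-1)(m-1)^2,$$

both of modulus greater than $3$.

The *block of type $i$ with end value $\zeta\in J$* consists of the four teeth

$$(\ast,z),\quad(z,Az),\quad(z,Bz),\quad(Bz,ABz),\qquad z=h_i(\zeta).$$

The entry $\ast$ is supplied by the preceding block. By the computation above and (11), these are indeed teeth. The first and third are small and the second is large. The fourth is large if $i=0$ and small if $i=1$. In both cases its successor is a small tooth with second entry $\zeta$. Since $h_i(J)\subset J$, blocks of arbitrary types can be attached indefinitely towards the past.

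Let $\mathcal Y$ be the family of polygons on $(-\infty,5\Pi]$ obtained in this way, with the last block occupying cycles $0,\dots,3$. This family is compact, being parametrised by the sequence of types and by $\zeta\in J$.

The history at the end of a block of type $i$ with end value $\zeta$ depends only on $i$ and $\zeta$. Denote it by $\Gamma_i(\zeta)$. It belongs to

$$X=\{\phi\in C[-D,0]:\phi(0)=0\}.$$

Both $\Gamma_i(\zeta)$ and the polygons are Lipschitz in $\zeta$.

For $\omega\in\{0,1\}^{\mathbb Z}$ there is a unique sequence $\zeta_k(\omega)\in J$ with $\zeta_k=h_{\omega_k}(\zeta_{k+1})$, and it depends continuously on $\omega$. It defines a polygon $Y^\omega$ on $\mathbb R$ whose history at time $4k\Pi$ is

$$\Phi_k(\omega)=\Gamma_{\omega_{k-1}}(\zeta_k(\omega)).$$

## 4. The transition map

We now determine how small differences between solutions of (3) travel through a cycle.

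Let $Y$ be a polygon with $N\ge2$ whose tooth in cycle $0$ is small. A *variation* of $Y$ consists of parameters $\varepsilon_j\to0$, positive numbers $M_j\to0$, and solutions $y_j,\tilde y_j$ on $[-\Pi,\infty)$ such that:

- $y_j$ and $\tilde y_j$ converge to $Y$ uniformly on $[-\Pi-D,2\Pi+D]$;
- the functions $v_j=(\tilde y_j-y_j)/M_j$ are uniformly bounded on $[-\Pi-D,-\Pi]$.

Here the subscript $j$ is a sequence index. By Lemma 1, the $v_j$ are uniformly bounded on every compact interval. Define the *input*

$$I_j(s)=\frac{G_{\varepsilon_j}(\tilde y_j(s-D))-G_{\varepsilon_j}(y_j(s-D))}{M_j}.$$

In this section, convergence on an interval means uniform convergence on its compact subsets. If $v_j\to w$ on an interval, then on its translate by $D$,

$$I_j\to w\ \text{ if }Y<0,\qquad I_j\to-mw\ \text{ if }Y>0,\qquad I_j\to0\ \text{ if }w=0.\tag{12}$$

The sign conditions refer to the original interval.

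**Lemma 3.** *The following hold within $(-\Pi,2\Pi+D)$.*

*(a) On an interval without contact times, $y_j'\to-1$ and $v_j(t)-v_j(t')\to0$.*

*(b) Suppose $v_j(t_0)\to w$, and $I_j\to w$ uniformly on a relative neighbourhood in $[t_0,t_1]$ of the contact times in that interval. Then $v_j\to w$ on $[t_0,t_1]$.*

*(c) Let $t$ be an interior point or the right endpoint of a rising edge. If $I_j\to w$ near $t$, then $v_j\to w$ near $t$.*

*(d) If $v_j\to w$ on $E_2$ in cycle $0$, then $v_j\to w$ on $(\sigma+D,q+D)$.*

*Proof.* By (8),

$$v_j(t)=\mu_0v_j(t_0)+\int_{t_0}^tI_j\,\mu\,ds.$$

By (6) and (7), $\varepsilon_j\log Z_\nu\to R(t)$ uniformly in $\nu$ and $t$. This has two consequences.

First, on a compact set without contact times we have $H(s)\le R(s)-\delta\le R(t)-\delta$ for some $\delta>0$ and all $s\le t$. So the $\mu$-mass of this set tends to $0$. This proves (b) and the second assertion of (a). The first assertion of (a) follows directly from (3).

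Second, $\mu_0\to0$ wherever $R(t)>R(t_0)$. Since $R$ strictly increases on rising edges, (c) follows by taking $t_0$ slightly to the left of the given point.

For (d), let $t$ lie in a compact subset of $(\sigma+D,q+D)$, and take $t_0=\sigma+D-\delta$ with $\delta$ small. A rising edge ends at $\sigma+D$, so $\mu_0\to0$. The function

$$Q(s)=s+\lambda'+(1-\nu)y_j(s-D)+\nu\tilde y_j(s-D)$$

is increasing, because solutions of (3) have slope greater than $-1$. By (4), $H_\nu\le Q+C\varepsilon_j$ everywhere, and $H_\nu\ge Q-C\varepsilon_j$ on $[\sigma+D+\delta,t]$ for large $j$. Therefore

$$\int_{\sigma+D-\delta}^{\sigma+D+\delta}\mu\,ds\le\frac{2\delta\,e^{2C}}{t-\sigma-D-\delta}.$$

On $[\sigma+D+\delta,t]$ we have $I_j\to w$ by (12). Let $j\to\infty$, and then $\delta\to0$. ∎

By (a), we may pass to a subsequence along which $v_j$ converges to a constant on each $E_i$. Denote these constants on $E_1,E_2$ by $a,b$ in cycle $0$, by $a',b'$ in cycle $1$, and by $a'',b''$ in cycle $2$. The next lemma says that only $a$ and $b$ are remembered.

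**Lemma 4.** *If $a=b=0$, then $v_j\to0$ on $[\Pi,\infty)$.*

*Proof.* By (2), $[\ell-D,0]\subset E_1$. Since $\ell\in E_2$, Lemma 3(b) gives $v_j\to0$ on $[\ell,D]$, and hence on $(\sigma,D]$. Parts (d) and (b) then give $v_j\to0$ on $(\sigma+D,2D]$.

Next,

$$\Pi-\lambda<2D<\sigma+2D<\Pi+mz/n.\tag{13}$$

The last inequality reads $n\sigma-mz<m-1$. If $\sigma=z$, it follows from $z<1$. If $\sigma=p$, it follows from $mu<m-1$.

Since $u'=z$, (13) says that $[2D,\sigma+2D]$ lies in the interval $E_1$ of cycle $1$. By Lemma 3(a), $v_j\to0$ on $(\sigma+D,\sigma+2D+\delta]$ for some $\delta>0$. This contains a closed interval of length $D$, so Lemma 1(i) extends the convergence to $(\sigma+D,\infty)$. Finally, $\sigma+D<\Pi$. ∎

**Lemma 5.** *Suppose the $y_j$ are solutions on all of $\mathbb R$ and are uniformly Lipschitz. Then*

$$a'=a,\qquad b'=ma-(m-1)b.$$

*If the tooth of cycle $1$ is large, then also*

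$$a''=a,\qquad b''=mb'-(m-1)b.$$

*Proof.* Replacing $y_j$ by $y_j(\cdot+\alpha M_j)$ gives another variation. By Lemma 3(a), this adds $\alpha$ to the limit of $v_j$ on every $E_i$. Each asserted identity is invariant under this operation. We may therefore choose $\alpha$ separately in each step.

*Step 1: $a'=a$.* Arrange that $a=0$. Then $v_j\to0$ near $-1/n\in E_1$. By Lemma 3(c), $v_j\to0$ near $-1/n+D=d$, and then near $d+D$. The latter is the peak at which the next $E_1$ begins, so $a'=0$. The same argument in cycle $1$ gives $a''=a'$.

*Step 2: the formula for $b'$.* Arrange that $b=-ma$, and call this number $w$. Since $Y>0$ on $[\ell-D,0)\subset E_1$, the input tends to $w$ on $[\ell,D)$. By Lemma 3(b), $v_j\to w$ on $(\sigma,D)$. Since $Y<0$ on $(\sigma,d)$, parts (d) and (b) give $v_j\to w$ on $(\sigma+D,d+D)$.

This interval contains the positive valley $q+D$. The time $q+2D$ is the peak at which the next $E_2$ begins. By (12) and Lemma 3(c), $b'=-mw$, which equals $ma-(m-1)b$.

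Now assume that the tooth $(u',z')$ of cycle $1$ is large.

*Step 3: the limit on $E_3$ in cycle $1$ is $b$.* Arrange that $b=0$. By Lemma 3(d), $v_j\to0$ on $(\sigma+D,q+D)$. The time $\Pi+u'$ is interior to the rising edge that ends at $q+2D$. Together with (13), this gives $\Pi+u'-D\in(\sigma+D,q+D)$. Applying Lemma 3(c) twice, $v_j\to0$ near $\Pi+u'$ and then near $\Pi+u'+D$, where $E_3$ begins.

*Step 4: the formula for $b''$.* Arrange that $b=-mb'$, and call this number $w$. Measure time from $\Pi$. By Step 3, $v_j\to w$ on $E_3$, which ends at the positive valley

$$t_*=D+(u'+mz')/n.$$

The following rising edge is $[t_*,z'+D]$. The interval $[t_*-D,z')$ lies in the positive part of $E_2$, where $v_j\to b'$. So the input tends to $w$ on a neighbourhood of $[t_*,z'+D)$, and Lemma 3(b) gives $v_j\to w$ near $t_*$.

The next $E_2$ begins at the peak $t_*+D$. Hence $b''=-mw$, which equals $mb'-(m-1)b$. ∎

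For $a=0$ these formulas give $b'=-(m-1)b$ and $b''=-(m^2-1)b$, the slopes of $A$ and $B$. Consequently:

$$\text{a block of type }i\text{ sends the limits }(0,b)\text{ to }(0,T_i'\,b).\tag{14}$$

We also need a uniform form of Lemma 4. We apply it to cycle $2$ of a block, whose tooth is always small.

**Corollary 6.** *For every $\eta>0$ there are $C_\eta,r_\eta>0$ such that the following holds for small $\varepsilon$. Let $y,\tilde y$ be solutions on $[\Pi,\infty)$, both within $r_\eta$ of the same $Y\in\mathcal Y$ on $[\Pi-D,4\Pi+D]$. Then $\Delta=\tilde y-y$ satisfies*

$$\sup_{[3\Pi,8\Pi]}|\Delta|\le C_\eta\big(|\Delta(2\Pi)|+|\Delta(2\Pi+\ell)|\big)+\eta\,\|\Delta_\Pi\| .\tag{15}$$

*Proof.* Otherwise there are counterexamples with $C_\eta=j$, $r_\eta=1/j$ and $\varepsilon_j\to0$. By compactness, we may assume that their polygons converge. Taking $M_j=\|\Delta_\Pi\|>0$ and moving the time origin to $2\Pi$ gives a variation. Since the $v_j$ are bounded, the failure of (15) together with (10) forces $a=b=0$. It also forces $\sup_{[\Pi,6\Pi]}|v_j|>\eta$, which contradicts Lemma 4. ∎

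## 5. Proof of the theorem

### The Poincaré map

By Lemma 1 and compactness, if $\|y_0-Y_0\|\le r$ for some $Y\in\mathcal Y$, then

$$|y-Y|\le Cr+o(1)\quad\text{on }[-D,5\Pi].\tag{16}$$

Here and below, $o(1)$ tends to $0$ as $\varepsilon\to0$, uniformly over $\mathcal Y$.

Choose $\delta_0>0$ so that, for all $Y\in\mathcal Y$, the closed $\delta_0$-neighbourhoods of $0$, $2\Pi$ and $4\Pi$ lie in intervals $E_1$. Let $U$ be the open $r_0$-neighbourhood in $X$ of $\{Y_0:Y\in\mathcal Y\}$, with $r_0$ small.

By (3), (16) and Lemma 2, for small $\varepsilon$ every solution starting in $U$ has slope less than $-1/2$ within distance $\delta_0$ of $2\Pi$ and of $4\Pi$. It has exactly one zero in each of these two neighbourhoods. Let $s(\phi)$ be the zero near $4\Pi$ of the solution with $y_0=\phi$, and set

$$P(\phi)=y_{s(\phi)}.$$

The map $P:U\to X$ is $C^1$, because the crossing is transverse and $s(\phi)>D$; see [10]. For fixed $\varepsilon$, the set $P(U)$ is bounded and equi-Lipschitz, hence relatively compact. By (2), the return time in the original variables lies between $8\tau$ and $12\tau$ if $\delta_0$ is small.

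Say that an orbit $(\phi_k)_{k\in\mathbb Z}$ of $P$ *$r$-shadows* $\omega$ if $\|\phi_k-\Phi_k(\omega)\|\le r$ for all $k$.

### Existence of shadowing orbits

**Lemma 7.** *There is $C_0$ such that the following holds for every sufficiently small $r>0$ and all small $\varepsilon$, depending on $r$. For $i\in\{0,1\}$, there is a continuous $J$-valued function $F_i$ on the set of $\phi\in X$ satisfying*

$$\|\phi-\Gamma_{i'}(z)\|\le r\quad\text{for some }i'\in\{0,1\},\ z\in h_i(J'),$$

*and for any such $\phi,z$,*

$$|F_i(\phi)-T_i(z)|\le C_0r,\qquad \|P(\phi)-\Gamma_i(F_i(\phi))\|\le r.$$

*Proof.* Let $Y\in\mathcal Y$ have last two types $i',i$ and end value $T_i(z)$. Let $y$ be the solution with $y_0=\phi$. By (16), $y=Y+O(r)$ for small $\varepsilon$. So the zero of $y$ near $2\Pi$ is $2\Pi+t_*$ with $t_*=O(r)$. Since $Y$ is Lipschitz, the translate $\hat y=y(\cdot+t_*)$ is also within $O(r)$ of $Y$ on $[\Pi-D,4\Pi+D]$. Put

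$$w=\hat y(2\Pi+\ell)+\ell,\qquad F_i(\phi)=T_i(B^{-1}(w)).$$

By (10), $w=B(z)+O(r)$. This gives the first estimate, and $F_i(\phi)\in J$ for small $r$.

Let $\tilde Y\in\mathcal Y$ have the same types as $Y$ and end value $F_i(\phi)$. Then $\tilde Y=Y+O(r)$, and $\tilde Y$ agrees with $\hat y$ at $2\Pi$ and at $2\Pi+\ell$. The solution $\tilde y$ with history $\tilde Y_0$ satisfies $\tilde y=\tilde Y+o(1)$. Applying (15) to $\hat y$ and $\tilde y$ gives

$$|\hat y-\tilde Y|\le C\eta r+o(1)\quad\text{on }[3\Pi,4\Pi+D],$$

with $C$ independent of $\eta$ and $r$.

Near $4\Pi$ we have $\tilde Y(t)=4\Pi-t$. So the zero of $\hat y$ there is within $C\eta r+o(1)$ of $4\Pi$. Since $\tilde Y$ is Lipschitz and $\tilde Y_{4\Pi}=\Gamma_i(F_i(\phi))$,

$$\|P(\phi)-\Gamma_i(F_i(\phi))\|\le C'\eta r+o(1).$$

First choose $\eta=1/(2C')$. Then take $r$ small enough for Corollary 6 to apply, and finally take $\varepsilon$ small. ∎

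**Proposition 8.** *For every $r_1>0$ and all small $\varepsilon$, every $\omega$ is $r_1$-shadowed by an orbit of $P$.*

*Proof.* Take $r$ as in Lemma 7. Consider the set of sequences $(z_k,\chi_k)_{k\in\mathbb Z}$ with $z_k\in h_{\omega_k}(J')$, $\chi_k\in X$ and $\|\chi_k\|\le r$. It is a closed convex subset of $(\mathbb R\times X)^{\mathbb Z}$ with the product topology. Write $\phi_k=\Gamma_{\omega_{k-1}}(z_k)+\chi_k$ and define

$$z_k^{\rm new}=h_{\omega_k}\big(z_{k+1}+T_{\omega_k}(z_k)-F_{\omega_k}(\phi_k)\big),\qquad \chi_{k+1}^{\rm new}=P(\phi_k)-\Gamma_{\omega_k}(F_{\omega_k}(\phi_k)).$$

Since $h_i(J')\subset\operatorname{int}J'$, Lemma 7 shows that this is a self-map for small $r$, independently of $\omega$. It is continuous, and its image is relatively compact because $P(U)$ is. By the Schauder–Tychonoff theorem it has a fixed point.

At a fixed point, $z_{k+1}=F_{\omega_k}(\phi_k)$, and hence $\phi_{k+1}=P(\phi_k)$. Also $|z_{k+1}-T_{\omega_k}(z_k)|\le C_0r$. Since each $h_i$ contracts by a factor less than $1/3$, we get $\sup_k|z_k-\zeta_k(\omega)|\le C_0r$. Thus $\|\phi_k-\Phi_k(\omega)\|\le Cr$, which is at most $r_1$ for small $r$. ∎

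### Uniqueness and nondegeneracy

**Proposition 9.** *There are $r_1\in(0,r_0/3)$ and an integer $L$ such that the following holds for small $\varepsilon$. Let $(\phi_k)_{k\in\mathbb Z}$ be an orbit that $r_1$-shadows some $\omega$. Let $(\psi_k)_{|k|\le L}$ be an orbit segment with*

$$M:=\max_{|k|\le L}\|\psi_k-\phi_k\|\le2r_1.$$

*Then $\|\psi_0-\phi_0\|\le M/2$.*

*Proof.* Suppose there are counterexamples with $r_1\to0$, $L\to\infty$ and $\varepsilon\to0$. We omit their index, and assume that their symbol sequences converge to some $\omega$.

Let $y^k$ and $\tilde y^k$ be the solutions through the two orbits, with time origins chosen so that $y^k_0=\phi_k$ and $\tilde y^k_0=\psi_k$. The $y^k$ are translates of one bounded solution $y$ on $\mathbb R$. By (16), for fixed $k$, both $y^k$ and $\tilde y^k$ converge locally uniformly to $Y^\omega(\cdot+4k\Pi)$.

*A Lipschitz bound.* For each counterexample, $S=\sup_{\mathbb R}|y'|$ is finite by (3). By (3), (10) and (16), $|(y^k)'|\le2$ at $2\Pi$ and at $2\Pi+\ell$, for all $k$. Apply (15) with $\eta=1/2$ to $y^k$ and $y^k(\cdot+h)$, divide by $h$, and let $h\to0$. The intervals $[3\Pi,8\Pi]$ of the translates $y^k$ cover the whole time axis of $y$. Hence $S\le4C_{1/2}+S/2$, and $S$ is uniformly bounded.

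*Passing to variations.* Put $v^k=(\tilde y^k-y^k)/M$. By Lemma 1(i), $v^k$ is bounded on each interval $[-D,T]$, uniformly in $k$. Let $s=s(\phi_k)$ and $\tilde s=s(\psi_k)$. The slope bound at the crossing gives

$$|\tilde s-s|\le2M|v^k(\tilde s)|,\tag{17}$$

and by definition

$$v^{k+1}(t)=v^k(t+\tilde s)+\frac{y^k(t+\tilde s)-y^k(t+s)}{M}.\tag{18}$$

Thus $v^{k+1}$ is also bounded on $[-\Pi-D,0]$. So each pair $(y^k,\tilde y^k)$ is a variation to which Lemmas 4 and 5 apply.

*The contradiction.* Pass to a diagonal subsequence. We have $v^k(0)=0$, and $v^k(\ell)\to b_k$ with $\sup_k|b_k|<\infty$. By (14), $v^k\to0$ near $4\Pi$ and $v^k\to T'_{\omega_k}b_k$ near $4\Pi+\ell$. Then (17) gives $\tilde s-s=o(M)$, and (18) gives

$$b_{k+1}=T'_{\omega_k}b_k\qquad(k\in\mathbb Z).$$

Since $|T_i'|>3$ and $(b_k)$ is bounded, every $b_k$ is zero. Lemma 4 now gives $v^{-1}\to0$ on $[\Pi,5\Pi]$. By (18), $v^0\to0$ uniformly on $[-D,0]$. This contradicts $\|\psi_0-\phi_0\|>M/2$. ∎

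### Conclusion

Fix $r_1$ as in Proposition 9, decreasing it if necessary, and take $\varepsilon$ small.

**Part 1.** By Proposition 8, each $\omega$ has an $r_1$-shadowing orbit $(\phi_k(\omega))$. If two orbits $r_1$-shadow $\omega$, applying Proposition 9 at every index shows that their supremum distance is at most half of itself. So the orbit is unique.

Uniqueness implies that $\omega\mapsto\phi_0(\omega)$ intertwines the shift with $P$. This map is also continuous. Indeed, if $\omega^j\to\omega$, relative compactness of $P(U)$ gives convergent subsequences of the corresponding orbits, and each limit is an orbit that $r_1$-shadows $\omega$.

For injectivity we use Nussbaum's theorem [17]: a solution on $\mathbb R$ of an autonomous constant-delay equation with analytic right-hand side is real analytic if its values lie in a compact subset of the domain of analyticity. Hence $\phi_0(\omega)$ determines the whole solution $y$.

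It also determines the successive crossing times $t_k$, with $t_0=0$. Each $t_{k\pm1}$ is the unique zero of $y$ near $t_k\pm4\Pi$. By (16) and the description of blocks,

$$y(t_k+3\Pi+\ell)>0\ \text{ if }\omega_k=0,\qquad y(t_k+3\Pi+\ell)<0\ \text{ if }\omega_k=1 .$$

So $\phi_0(\omega)$ determines $\omega$. Thus $\omega\mapsto\phi_0(\omega)$ is a conjugacy onto its compact image $\Lambda$.

**Part 2.** Let $\xi_{k+1}=DP(\phi_k)\xi_k$. Apply Proposition 9 to the orbit segment starting at $\phi_{-L}+h\xi_{-L}$, divide by $h$, and let $h\to0$. This gives

$$\|\xi_0\|\le\tfrac12\max_{|k|\le L}\|\xi_k\|.$$

The same holds at every index, so a bounded solution vanishes.

**Part 3.** The derivative $DP$ is compact, since $P$ is a compact map. At a periodic point of $\Lambda$, spectrum on the unit circle would therefore give an eigenvector, and hence a nonzero bounded solution in Part 2. So all periodic points in $\Lambda$ are hyperbolic.

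Changing one symbol of a periodic sequence gives a homoclinic orbit $(\phi_k)$. For large $k$, suppose $DP^{2k}$ sent a nonzero tangent vector of the local unstable manifold at $\phi_{-k}$ into the tangent space of the local stable manifold at $\phi_k$. This would again give a nonzero bounded solution, so it does not happen. The unstable dimension is finite and equals the stable codimension. Hence the intersection is transverse.

Finally, the suspension flow over $P|_\Lambda$ maps onto a compact invariant set of (1). This factor map has finite fibres, because a history determines the analytic solution $y$, which has finitely many zeros on bounded intervals. So (1) has infinitely many distinct periodic orbits.

A factor map with finite fibres preserves topological entropy [5, Theorem 17]. Abramov's formula for suspension flows [7], applied to the uniform Bernoulli measure, bounds the entropy below by $\log2$ divided by the mean return time. The return times are less than $12\tau$, so the entropy is at least $(\log2)/(12\tau)$. ∎
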